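\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Kb}{\mathbb{K}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Vc}{\mathcal{V}}
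\newcommand{\Ac}{\mathcal{A}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\on}{\ \mathrm{on}\ }

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[A $K$-theoretic Jacobian]{A $K$-theoretic Jacobian\\ and Geometric Class Field Theory in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend geometric class field theory from curves to smooth schemes of any dimension over any Noetherian base. To a smooth projective $X/S$ we attach a commutative group stack $\Jc_X$ of zero-cycles, built from the boundary maps in algebraic $K$-theory which underlie the higher Contou-Carr\`ere symbol. We prove that $X\to\Jc_X$ is universal for maps to commutative group schemes, and that the Cartier dual of $\Jc_X$ is the Picard stack of $X$. Extensions of $\Jc_X$ by $G$ classify $G$-torsors on $X$ when $G$ is finite locally free and, over a field, when $G$ is any commutative algebraic group. The main new input is a Chevalley restriction theorem for commuting matrices over $\Zb$, in a stable range.
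\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the Jacobian which belongs to the higher-dimensional Contou-Carr\`ere symbol. On a curve, the symbol is the local form of a global theorem: the Jacobian classifies the maps from the curve to commutative groups, and also the torsors under such groups. In higher dimensions the symbol and its reciprocity laws are available, through the work of Osipov--Zhu \cite{OZ}, Braunling--Groechenig--Wolfson \cite{BGW} and Gorchinskiy--Osipov \cite{GO}. We supply the global theorem. Readers who know the background may go directly to Theorems \ref{thm:J} and \ref{thm:Z}.

\subsection{The case of curves}

Let $X$ be a smooth projective curve over an algebraically closed field. Let $\Jc$ be its stack of line bundles, regarded as a complex of \textit{fppf} sheaves in degrees $-1$ and $0$. In Deligne's formulation \cite[Appendix]{BE}, geometric class field theory says that the Abel--Jacobi map $X\to\Jc$ induces isomorphisms
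\begin{equation}\label{eq:cft}
\Hom(\Jc,G)\cong H^0(X,G),\qquad \Ext^1(\Jc,G)\cong H^1(X,G)
\end{equation}
for all commutative algebraic groups $G$. For finite $G$, the second isomorphism describes the abelian coverings of $X$. For $G=\Gm$ and in families, the two together express the Cartier self-duality of $\Jc$.

The theory for curves is well developed. Relative and ramified versions are due to Deligne \cite[XVIII, \S1]{SGA4}, Contou-Carr\`ere \cite{CC1,CC2} and Guignard \cite{Gu}. Campbell--Hayash \cite{CH} derive the self-duality from the non-degeneracy of the Contou-Carr\`ere symbol. Arbitrary ground fields are treated in \cite{Nori}.

\subsection{Higher dimensions}

The isomorphisms \eqref{eq:cft} are the starting point of \cite{BGW}. That paper goes on to construct the symbol in dimension $n$, to identify it with a composite of boundary maps in $K$-theory, and to prove reciprocity. It does not return to \eqref{eq:cft}.

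Albanese varieties, with or without modulus \cite{Se,Ru}, account for the first isomorphism over a field. They cannot account for the second: a complex Enriques surface has a non-trivial double cover and a trivial Albanese variety. Over finite fields, the class field theory of Kato--Saito \cite{KS} and Kerz--Saito \cite{KeS} shows that one should use the whole group of zero-cycles. Over a field, and for sheaves with transfers on smooth schemes, there are the derived Albanese functors of \cite{BVK,BMS}. The Contou-Carr\`ere symbol, however, only differs from the tame symbol on non-reduced rings, so its Jacobian has to be defined on these. In this setting the closest result known to us is local: the universal property of the symbol proved in \cite{GO}.

\subsection{The Jacobian via boundary maps}

Let $S$ be a Noetherian scheme. For a smooth quasi-projective $U/S$ of pure relative dimension $n\geq 1$, let $\Zc_U$ be the sheaf associated with
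\[
T\longmapsto K_0\bigl(\text{perfect complexes on $U_T$ with support finite over $T$}\bigr).
\]
This is the sheaf of relative zero-cycles. It receives the Abel--Jacobi map $\AJ\colon U\to\Zc_U$, $x\mapsto[\Oo_x]$. If $U=X$ is projective, filtering $K$-theory by the relative dimension of supports gives a complex $C_2\to C_1\to C_0=\Zc_X$ of boundary maps. We put
\[
\Jc_X=[\,C_1/\partial C_2\longrightarrow C_0\,],
\]
see Definition \ref{def:J}. Over an algebraically closed field, the group of isomorphism classes of points of $\Jc_X$ is $CH_0(X)$. By Mumford's theorem on zero-cycles, $\Jc_X$ is in general not an algebraic stack. Nevertheless it behaves like the Jacobian of a curve.

\begin{theorem}\label{thm:J}
Let $X$ be smooth and projective over a Noetherian scheme $S$, of pure relative dimension $n\geq1$. Let $G$ be a commutative $S$-group scheme, locally of finite type.
\begin{enumerate}
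\item The map $\AJ^*\colon\Hom(\Jc_X,G)\to H^0(X,G)$ is bijective.
\item The map $\AJ^*\colon \Ext^1(\Jc_X,G)\to H^1(X,G)$ is injective if $G$ is smooth and separated. It is bijective if $G=\Gm$, if $G$ is finite locally free, or if $S$ is the spectrum of a field and $G$ is of finite type.
\item The map $\AJ^*$ identifies the Cartier dual $\underline{\Hom}(\Jc_X,\mathrm{B}\Gm)$ with the stack $T\mapsto\{\text{line bundles on }X_T\}$.
\end{enumerate}
\end{theorem}

For open varieties, where arbitrary ramification is allowed, we prove the following.

\begin{theorem}\label{thm:Z}
Let $U/S$ be smooth and quasi-projective, of pure relative dimension $n\geq 1$. Then all assertions of Theorem \ref{thm:J} hold with $(U,\Zc_U)$ in place of $(X,\Jc_X)$.
\end{theorem}

The homomorphisms and extensions in these theorems are those of abelian sheaves. No continuity and no compatibility with norms is assumed. The proofs are completed in \S\ref{sub:proof}.

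\subsection{Symbols and conductors}

Suppose that $U$ is a variety over a field $k$, that $A$ is a Noetherian $k$-algebra, and that $\xi$ is a saturated flag in $U$. The boundary maps of \cite[\S3]{BGW} define $\partial_\xi\colon K_n(A_{U,\xi})\to\Zc_U(A)$, where $A_{U,\xi}$ is the ring of iterated Laurent series along $\xi$. Boundary maps are linear over $K_*(U_A)$. Hence, by \cite[Theorem 1.2]{BGW}, the character of zero-cycles attached to a unit $g$ on $U_A$ sends $\partial_\xi\{f_1,\dots,f_n\}$ to the Contou-Carr\`ere symbol $(f_1,\dots,f_n,g)^{\pm1}$. Theorem \ref{thm:Z} says that there are no other characters.

Between $\Zc_U$ and $\Jc_X$ lie the Jacobians with modulus $\Jc_{X,D}$, defined in the same way from relative $K$-theory. Every character has a conductor:

\begin{theorem}\label{thm:cond}
Let $X/S$ be flat and projective, and let $D\subset X$ be a relative effective Cartier divisor such that $U=X\setminus D$ is smooth of pure relative dimension $n\geq1$.
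\begin{enumerate}
\item If $G$ is a closed subgroup of $\Res_{S'/S}\Gm$ for a finite flat $S'/S$, then $\varinjlim_m\Hom(\Jc_{X,mD},G)=G(U)$.
\item The map $\varinjlim_m\Ext^1(\Jc_{X,mD},\Gm)\to\Pic(U)$ is surjective.
\end{enumerate}
\end{theorem}

We do not prove that the map in (2) is injective. Part (1) implies that every abelian extension of the function field of a smooth variety comes from an isogeny onto some $\Jc_{X,D}$, see Corollary \ref{cor:isogeny}.

\subsection{Our approach through invariant theory}

On a curve, zero-cycles are parametrized by the symmetric powers, which are smooth and have flat covers by powers of the curve. In dimension $n$ their place is taken by the stacks of sheaves of length $d$. Locally these are quotients by $\GL_d$ of the scheme of $n$ commuting $d\times d$ matrices. For $n\geq3$ and large $d$, this scheme has components which do not come from points at all. We have to show that these components, and possible nilpotents, carry no additional characters or extensions.

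Let $B_d=\bigoplus_m B_{d,m}$ be the graded coordinate ring of the scheme of $n$ commuting $d\times d$ matrices over $\Zb$. Let $\Gamma_d=(\Zb[t_1,\dots,t_n]^{\otimes d})^{\Sf_d}$ be the ring of multisymmetric polynomials.

\begin{theorem}\label{thm:chev}
Suppose that $3m\leq d$. Then $B_{d,m}$ is a free $\Zb$-module. For every abelian group $N$, restriction to diagonal matrices is an isomorphism
\[
(B_{d,m}\otimes N)^{\GL_d}\cong\Gamma_{d,m}\otimes N,
\]
and $H^i(\GL_d,B_{d,m}\otimes N)=0$ for $i>0$.
\end{theorem}

In characteristic zero the statement on invariants holds in all degrees, by Vaccarino \cite{Va1} and Domokos \cite{Dom}. In positive characteristic, \cite{Va1} treats the underlying reduced scheme. We need the scheme itself, and also $H^1$. The stable range is enough, because an additive invariant of a sheaf $M$ is determined by its values on $M^{\oplus r}$ for large $r$.

Several ideas are borrowed. Treating cycles and rational equivalence separately follows Deligne and Campbell--Hayash. Deducing reciprocity from $\partial^2=0$ is the method of \cite{BGW}, where it is attributed to Gillet. Representation schemes of free resolutions were studied in the stable range, in characteristic zero, by Berest--Ramadoss \cite{BR}. The proof of Theorem \ref{thm:cond} is modelled on Tate's treatment of residues \cite{Ta}.

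\section{$K$-theory}

\subsection{Conventions}

Sheaves are \textit{fppf} sheaves on the category of Noetherian $S$-schemes, and $H^i$ and $\Ext^i$ refer to this site. Commutative groups are written additively. We identify strictly commutative group stacks with complexes of sheaves in degrees $-1,0$, as in \cite[XVIII, 1.4]{SGA4}. We write $\Kb(Y\on Z)$ for the non-connective $K$-theory spectrum of perfect complexes on $Y$ with support in $Z$ \cite{TT}.

An \emph{Artin point} of a scheme $T$ is a map $\Spec A\to T$, where $A$ is Artinian local with algebraically closed residue field. A Noetherian $T$ has finitely many Artin points $T_j$ such that $\Oo_T\to\prod_j\Oo_{T_j}$ is injective. This follows from primary decomposition and from the existence of flat Noetherian local extensions with prescribed residue field \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}.

\subsection{The Jacobian}

Let $(X,D)$ be as in Theorem \ref{thm:cond}, with $D$ possibly empty. Let $\Phi_i(T)$ be the set of closed subsets $Z\subset X_T$ whose fibres over $T$ have dimension at most $i$ and meet $D$ in dimension at most $i-1$. Put $K^{(-1)}=0$ and
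\[
K^{(i)}(T)=\tau_{\geq0}\varinjlim_{Z\in\Phi_i(T)}\fib\bigl(\Kb(X_T\on Z)\to\Kb(D_T\on Z\cap D_T)\bigr).
\]
The set $\Phi_0(T)$ consists of the closed subsets of $U_T$ which are finite over $T$. So $K^{(0)}$ depends only on $U$, and makes sense for every smooth quasi-projective $U$.

\begin{definition}\label{def:J}
Let $C_i$ be the sheaf associated with $\pi_i(K^{(i)}/K^{(i-1)})$, so that $C_0=\Zc_U$. The boundary maps $\partial$ make $C_\bullet$ a complex. The \emph{Jacobian} of $(X,D)$ is $\Jc_{X,D}=[C_1/\partial C_2\to C_0]$. We write $\Jc_X=\Jc_{X,\emptyset}$.
\end{definition}

The construction commutes with Noetherian base change. For every abelian sheaf $G$ there is an exact sequence
\begin{equation}\label{eq:les}
\begin{aligned}
0\to\Hom(\Jc_{X,D},G)&\to\Hom(\Zc_U,G)\to\Hom(C_1/\partial C_2,G)\\
\to\Ext^1(\Jc_{X,D},G)&\to\Ext^1(\Zc_U,G)\to\Ext^1(C_1/\partial C_2,G).
\end{aligned}
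\end{equation}

\begin{example}\label{ex:C1}
Let $D=\emptyset$. By localization \cite[7.4]{TT}, $C_i$ is associated with
\[
T\longmapsto\varinjlim K_i(X_T\setminus Z'\on Z\setminus Z'),\qquad Z'\subset Z,\quad Z'\in\Phi_{i-1}(T),\quad Z\in\Phi_i(T).
\]
For an algebraically closed field $k$, d\'evissage identifies $C_\bullet(k)$ with the Gersten complex $\bigoplus_{\dim x=i}K_i(k(x))$. Thus $\pi_0\Jc_X(k)=CH_0(X_k)$ and $\pi_1\Jc_X(k)=H^{n-1}(X_k,\mathcal{K}_n)$.
\end{example}

\subsection{Sheaves with finite support}\label{sub:M}

Let $U/S$ be as in Theorem \ref{thm:Z}. Let $\Mc(T)$ be the exact category of coherent sheaves on $U_T$ which are flat over $T$ and whose support is finite over $T$.

\begin{lemma}\label{lem:pres}
The sheaf $\Zc_U$ is associated with $T\mapsto K_0(\Mc(T))$.
\end{lemma}

\begin{proof}
Both presheaves commute with the limit defining a henselization, so we may assume that $T$ is henselian local. Let $\mathsf{A}$ be the abelian category of all coherent sheaves on $U_T$ with support finite over $T$. By the Artin--Rees lemma, $D^b(\mathsf A)$ is the category of bounded complexes on $U_T$ with cohomology in $\mathsf A$. Since $U$ is smooth, such a complex is perfect if and only if it has finite Tor-dimension over $T$.

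The subcategory $\Mc(T)\subset\mathsf A$ is closed under extensions and kernels of epimorphisms. So it suffices to show that every object of $\mathsf A$ is a quotient of an object of $\Mc(T)$. Indeed, taking resolutions then identifies $D^b(\Mc(T))$ with the complexes of finite Tor-dimension.

It is enough to treat $\Oo_Z$, where $Z\subset U_T$ is finite over $T$ and local, with closed point $x$. Choose $f_1,\dots,f_n\in\Oo_{U_T,x}$ which vanish on $Z$ and form a system of parameters on the closed fibre. Near $x$ they cut out a flat quasi-finite $T$-scheme. As $T$ is henselian, $\Oo_{U_T,x}/(f_1,\dots,f_n)$ is finite and flat over $T$. It surjects onto $\Oo_Z$.
\end{proof}

Let $\Mc_d$ be the stack of objects of $\Mc$ of degree $d$. If $S$ and $U$ are affine, then $\Mc_d=[Y/\GL_d]$, where $Y$ is the affine $S$-scheme of algebra homomorphisms $\Oo(U)\to\Mat_d$. There are morphisms
\[
U^d\xrightarrow{\ \epsilon\ }\Mc_d\xrightarrow{\ \sigma\ }\Sym^dU=U^d/\Sf_d ,
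\]
whose composite is the quotient map. Here $\epsilon(x_1,\dots,x_d)=\bigoplus\Oo_{x_i}$, and $\sigma$ is the Grothendieck--Deligne norm map, defined by determinants \cite[XVII, 6.3]{SGA4}. It is additive in exact sequences. We call the geometric points in the image of $\epsilon$ \emph{split}. An open substack of $\Mc_{d_1}\times\dots\times\Mc_{d_h}$ is \emph{saturated} if it is the preimage of an open subset of $\prod\Sym^{d_i}U$.

Let $0\to M'\to M\to M''\to0$ be exact in $\Mc(T)$. Pushing out along multiplication by a variable $\lambda$ on $M'$ gives an extension $M_\lambda\in\Mc(\Ab^1_T)$ of $M''$ by $M'$, with
\begin{equation}\label{eq:rees}
M_\lambda\cong M\ \text{ where $\lambda$ is invertible},\qquad M_0=M'\oplus M''.
\end{equation}
Hence every geometric point of $\Mc_d$ specializes to a split point with the same image under $\sigma$. It follows that an open substack $\Vc\subset\Mc_d$ contains a saturated open neighbourhood of each of its split points, namely the preimage of the open set $\sigma\epsilon(\epsilon^{-1}\Vc)$.

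\section{Commuting matrices in the stable range}

\subsection{Free algebras}

Fix $d$. For an associative graded ring $F$ with $F_0=\Zb$, let $B(F)$ be the graded commutative ring representing homomorphisms $F\to\Mat_d$. Put $I(F)=B(F)^{\GL_d}$. Thus $B_d=B(P)$ for $P=\Zb[t_1,\dots,t_n]$. We call $F$ \emph{free} if it is a free associative ring on generators of positive degree, finitely many in each degree. We use the following known results.

\begin{theorem}\label{thm:classical}
Let $V$ be a finite-dimensional vector space over an algebraically closed field $k$. Let $R$ be the coordinate ring of a finite direct sum of copies of $\End(V)$, $V$ and $V^\vee$.
\begin{enumerate}
\item[(a)] \textup{(Donkin \cite{Do1,Do2})} $R$ has a good filtration, so $H^i(\GL(V),R)=0$ for $i>0$. Its invariants are generated by the coefficients $c_l(w)$ of $\det(1+tw)$ and by the functions $\varphi(wv)$. Here $w$ runs through the words in the endomorphisms, $v$ through the vectors, and $\varphi$ through the covectors.
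\item[(b)] \textup{(Procesi \cite{Pr})} If $k$ has characteristic zero, the traces of non-empty cyclic words and the $\varphi(wv)$ generate the invariants, and satisfy no relation in degrees at most $\dim V$.
\item[(c)] \textup{(Donkin, Zubkov, Vaccarino; see \cite{Va2} and \cite[\S1]{Ch})} For free $F$, the determinant induces an isomorphism $\Gamma^d_{\Zb}(F)^{\mathrm{ab}}\cong I(F)$ from the abelianized $d$-th divided power.
\end{enumerate}
\end{theorem}

For $0\leq a\leq d$, let $\GL_{d-a}\subset\GL_d$ act on the last $d-a$ coordinates. Consider the $I(F)$-algebra map
\[
\theta\colon I(F)\otimes\Sym(F_{>0}\otimes\Zb^{a\times a})\longrightarrow B(F),\qquad w\otimes e_{ij}\longmapsto w_{ij}\quad(1\leq i,j\leq a),
\]
where $w_{ij}$ is a matrix entry of $w$ in the universal representation. It is natural in $F$.

\begin{lemma}\label{lem:theta}
Let $F$ be free and $k$ algebraically closed. In degrees at most $d-a$, the map $\theta\otimes k$ is an isomorphism onto $(B(F)\otimes k)^{\GL_{d-a}}$.
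\end{lemma}

\begin{proof}
Write each generator $x$ as a block matrix $\left(\begin{smallmatrix}x_{11}&x_{12}\\x_{21}&x_{22}\end{smallmatrix}\right)$, with $x_{11}$ of size $a$. For a word $w=x^1\cdots x^r$ define an $a\times a$ matrix by
\[
p_w=x^1_{11}\quad(r=1),\qquad p_w=x^1_{12}\,x^2_{22}\cdots x^{r-1}_{22}\,x^r_{21}\quad(r\geq2).
\]
By Theorem \ref{thm:classical}(a), the ring $R=(B(F)\otimes k)^{\GL_{d-a}}$ is generated by the entries of the $p_w$ and by the $c_l(w(x_{22}))$.

The upper left block of $w$ is $p_w$ plus a sum of products of matrices $p_{w'}$ with $w'$ shorter. By induction, the entries of all $p_w$ lie in the image of $\theta\otimes k$. Let $\mathfrak q\subset R$ be the ideal which they generate, and let $R'$ be the subalgebra generated by the $c_l(w(x_{22}))$. Then $R=R'+\mathfrak q$. Setting all blocks except $x_{22}$ to zero kills $\mathfrak q$ and is injective on $R'$. It also kills $c_l(w(x))-c_l(w(x_{22}))$, so this difference lies in $\mathfrak q$. As $c_l(w(x))\in I(F)$, surjectivity follows by induction on the degree.

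Consider the graded polynomial ring with one generator for each non-empty cyclic word and $a^2$ generators for each non-empty word. Let $h_m$ be its dimension in degree $m$. By Theorem \ref{thm:classical}(b), the source of $\theta$ is free of rank at most $h_m$ in degree $m$, while $B(F)_m^{\GL_{d-a}}$ has rank $h_m$ for $m\leq d-a$. The latter group is saturated in $B(F)_m$, so $\dim R_m\geq h_m$. This proves injectivity.
\end{proof}

\subsection{The restriction theorem}

Lemma \ref{lem:theta} says that in the stable range the $\GL_{d-a}$-invariants form a free module over the $\GL_d$-invariants. We apply this to a resolution of $P$.

\begin{proof}[Proof of Theorem \ref{thm:chev}]
We refer to the internal grading as the weight.

\emph{Step 1: a bounded complex.} Choose a simplicial resolution $F_\bullet\to P$, obtained from $\Zb$ by freely attaching cells of positive weight, finitely many in each weight. This can be done by induction on the weight. Once the cells of weight less than $m$ are attached, the normalized complex in weight $m$ is a bounded complex of finitely generated free groups. A cell of weight $m$ adds one generator to it and does not affect lower weights. So finitely many such cells turn it into a resolution of $P_m$.

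The functors $B(-)$ and $\Gamma^d_\Zb(-)^{\mathrm{ab}}$ preserve reflexive coequalizers. Hence $\pi_0B(F_\bullet)=B_d$. By Theorem \ref{thm:classical}(c), also $\pi_0I(F_\bullet)=\Gamma^d_\Zb(P)=\Gamma_d$. Form the bar complexes
\[
B(F_p)\otimes \bigl(I(F_p)_{>0}\bigr)^{\otimes q}\otimes\Gamma_d\qquad(q\geq 0),
\]
which compute $B(F_p)\otimes^{\mathbf L}_{I(F_p)}\Gamma_d$. Normalize in $p$, take the total complex, and let $Q$ be its part of weight $m$. This is a complex of $\GL_d$-modules which are finitely generated and free over $\Zb$, and
\[
H_0(Q)=(B_d\otimes_{\Gamma_d}\Gamma_d)_m=B_{d,m}.
\]

The complex $Q$ is bounded. Indeed, only $q\leq m$ contributes. For fixed $q$, the term above embeds simplicially in $B(F_\bullet)^{\otimes(q+1)}\otimes\Gamma_d$. There a monomial of weight $m$ involves at most $m$ cells, each of weight at most $m$, so it is degenerate for large $p$.

\emph{Step 2: its invariants.} Let $k$ be algebraically closed and let $m\leq d-a$. The terms of $Q\otimes k$ are $\GL_{d-a}$-acyclic by Theorem \ref{thm:classical}(a). By Lemma \ref{lem:theta}, taking $\GL_{d-a}$-invariants yields the bar complexes of the free $I(F_p)$-modules $I(F_p)\otimes\Sym(F_{p,>0}\otimes\Zb^{a\times a})$, tensored with $k$. Moreover, $F_{\bullet,>0}\to P_{>0}$ is a homotopy equivalence of simplicial graded abelian groups. Therefore
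\begin{equation}\label{eq:inv}
(Q\otimes k)^{\GL_{d-a}}\simeq\bigl(\Sym(P_{>0}\otimes\Zb^{a\times a})\otimes\Gamma_d\bigr)_m\otimes k,
\end{equation}
which is concentrated in homological degree $0$.

\emph{Step 3: exactness.} Take $a=2m$, which is allowed because $3m\leq d$. Suppose that $Q\otimes k$ has homology in a positive degree, and let $j$ be the largest such degree. The boundaries in degree $j$ have a finite left resolution by terms of $Q\otimes k$. So they are $\GL_{d-a}$-acyclic, and every invariant boundary is the boundary of an invariant. It follows that
\[
H_j(Q\otimes k)^{\GL_{d-a}}=H_j\bigl((Q\otimes k)^{\GL_{d-a}}\bigr)=0.
\]

On the other hand, let $v$ be a highest weight vector of a simple $\GL_d$-submodule of $H_j(Q\otimes k)$, with highest weight $\mu$. Then $\mu$ is dominant and is a sum of at most $m$ roots, so $\mu_i=0$ for $m<i\leq d-m$. Let $\alpha$ be a positive root of the block $\GL_{d-2m}$ on these middle coordinates. The reflection in $\alpha$ fixes $\mu$, so neither $\mu+l\alpha$ nor $\mu-l\alpha$ occurs in the submodule for $l>0$. Hence the middle block fixes $v$. This block is conjugate to $\GL_{d-a}$, which is a contradiction.

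\emph{Step 4: conclusion.} We have shown that $Q\otimes k$ resolves $B_{d,m}\otimes k$ for every $k$. So $B_{d,m}$ is free. By \eqref{eq:inv} with $a=0$, the map from $\Gamma_{d,m}$ to the Hochschild complex $C^\bullet(\GL_d,B_{d,m})$ is a quasi-isomorphism after tensoring with any field. Both sides are complexes of flat groups, so the same is true after tensoring with any $N$. Finally, restriction to diagonal matrices is left inverse to $\Gamma_d\to B_d$.
\end{proof}

\subsection{Lifting invariants}

Let a reductive group scheme $H$ over a Noetherian ring $\Lambda$ act on a finitely generated $\Lambda$-algebra $B$. Then $B^H$ is finitely generated \cite{FvdK}. Moreover, for a finite equivariant $B$-module $L$, each $H^i(H,L)$ is a finite $B^H$-module \cite{vdK}.

\begin{lemma}\label{lem:lift}
In this situation, let $\af\subset B$ be an $H$-stable ideal. If $u\in(L/\af L)^H$ lifts to $(L/\af^mL)^H$ for all $m\geq1$, then it lifts to $L^H$.
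\end{lemma}

\begin{proof}
Let $F^m$ be the image of $H^1(H,\af^mL)$ in $F^1=H^1(H,\af L)$. The obstruction $\delta u\in F^1$ lies in every $F^m$. Apply the results just quoted to the Rees algebra. The algebra $\bigoplus_m(\af^m)^H$ and its module $\bigoplus_{m\geq1}H^1(H,\af^mL)$ are generated in degrees at most $c$, for some $c$. Hence $F^{c(e+1)}\subset(\af^H)^eF^1$ for all $e$. By Krull's intersection theorem, $(1+b)\,\delta u=0$ for some $b\in\af^H$. But $b\,\delta u=\delta(bu)=0$.
\end{proof}

\section{Zero-cycles via commuting matrices}

Throughout this section $U/S$ is as in Theorem \ref{thm:Z}. We write $\Zc=\Zc_U$ and $M^r=M^{\oplus r}$.

\subsection{Local coordinates}\label{sub:coord}

Let $\Spec A$ be an Artin point of $S$ and let $x\in U_A$ be a closed point. Choose a section through $x$ and coordinates $t_1,\dots,t_n$ along it. An $n$-tuple of commuting nilpotent $d\times d$ matrices over a Noetherian $A$-algebra $A'$ then defines an object of $\Mc_d(A')$. Every object of $\Mc_d(A)$ supported at $x$ arises in this way. In particular we obtain morphisms
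\[
\Nc_{d,m}=\bigl[\Spec(A\otimes B_d/B_{d,>m})\,/\,\GL_d\bigr]\longrightarrow\Mc_d .
\]

\subsection{Null morphisms}

\begin{definition}
Let $\Vc\subset\Mc_{e_1}\times\dots\times\Mc_{e_h}$ be a saturated open substack and let $G$ be an $S$-group scheme. A morphism $\phi\colon\Vc\to G$ is \emph{null} if it vanishes on the preimage of $\Vc$ in $U^{e_1+\dots+e_h}$.
\end{definition}

\begin{proposition}\label{prop:null}
Let $T$ be Noetherian and let $M_i\in\Mc_{d_i}(T)$ for $1\leq i\leq h$. There is an integer $r_0$ with the following property. For all $r_1,\dots,r_h\geq r_0$ and every null morphism $\phi$ on a saturated open substack of $\prod\Mc_{r_id_i}$, we have
\[
\phi(M_1^{r_1},\dots,M_h^{r_h})=0
\]
on the open subset of $T$ where the left side is defined.
\end{proposition}

\begin{proof}
Locally on $S$, the unit section of $G$ lies in an affine open subset. Its preimage under $\phi$ contains all split points of $\Vc$, so it is all of $\Vc$. Composing with functions which vanish on the unit section, we may assume that $\phi$ is a regular function.

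Finitely many Artin points detect functions on $T$, so we may assume that $S=T=\Spec A$ is an Artin point. Decompose each $M_i$ according to its support and pull $\phi$ back along the direct sum maps. This reduces us to the case where each $M_i$ is supported at a single point. By \S\ref{sub:coord}, $M_i$ is then a tuple of commuting nilpotent matrices over $A$.

Let $R$ be the graded ring of invariants of $\prod\GL_{d_i}$ in $A\otimes B_{d_1}\otimes\dots\otimes B_{d_h}$. Over the residue field, each $M_i$ can be made strictly upper triangular, so zero lies in the closure of the orbit of $M=(M_1,\dots,M_h)$. Hence the elements of $R_{>0}$ take values in $\mf_A$ at $M$. As $R$ is finitely generated and $\mf_A$ is nilpotent, there is an $m\geq1$ such that $R_{>m}$ vanishes at $M$. We show that $r_0=3m$ works.

Suppose that $\phi$ is defined at $(M_i^{r_i})_i$. Since $\Vc$ is saturated, $\phi$ is defined on all commuting nilpotent tuples of sizes $r_id_i$. Scaling the matrices by a variable $\lambda$, we obtain
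\[
f(\lambda)=\phi\bigl((\lambda M_1)^{r_1},\dots,(\lambda M_h)^{r_h}\bigr)\in A[\lambda].
\]
The function $(N_i)_i\mapsto\phi((N_i^{r_i})_i)$ on nilpotent tuples of sizes $d_i$ is invariant under conjugation. Its Taylor expansion at zero is therefore $\sum_j\psi_j$ with $\psi_j\in R_j$, and the coefficient of $\lambda^j$ in $f$ is $\psi_j(M)$. So $\deg f\leq m$.

Next, the Taylor coefficients of $\phi$ itself are invariants in $A\otimes\bigotimes_iB_{r_id_i}$. They vanish on diagonal matrices because $\phi$ is null. As $r_id_i\geq3m$, Theorem \ref{thm:chev}, applied to one factor at a time, shows that the coefficients of degree at most $m$ are zero. So $\lambda^{m+1}$ divides $f$. Hence $f=0$, and in particular $f(1)=0$.
\end{proof}

\subsection{Local sections of an extension}

Let $G$ be a smooth separated commutative $S$-group scheme. Consider an extension
\[
0\to G\to E\to\Zc\to0,
\]
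together with a lift $s_1\colon U\to E$ of $\AJ$. The extension defines a $G$-torsor on each $\Mc_d$.

\begin{lemma}\label{lem:formal}
In the situation of \S\ref{sub:coord}, this torsor is trivial on $\Nc_{d,m}$ for all $d$ and $m$.
\end{lemma}

\begin{proof}
Adding a zero block gives a map $\Nc_{d,m}\to\Nc_{d+1,m}$. It changes the torsor by one which comes from $\Spec A$, and such a torsor is trivial. So we may assume $d\geq3m$. The map $\Nc_{d,0}\to\Zc$ factors through $\Spec A$, because $\Zc$ is a sheaf of sets. Hence the torsor has a section over $\Nc_{d,0}$. The obstruction to extending a section from $\Nc_{d,j-1}$ to $\Nc_{d,j}$ lies in $H^1(\GL_d,B_{d,j}\otimes\Lie G_A)$. For $j\leq m$ this group is zero by Theorem \ref{thm:chev}.
\end{proof}

A \emph{normalized lift} on a saturated open $\Vc\subset\Mc_d$ is a morphism $t\colon\Vc\to E$ over $\Zc$ such that $t(\epsilon(x_1,\dots,x_d))=\sum s_1(x_i)$.

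\begin{proposition}\label{prop:local}
The stack $\Mc_d$ is covered by saturated open substacks which admit normalized lifts.
\end{proposition}

\begin{proof}
Fix a split geometric point $M_0$, with values in a field $k$. By \S\ref{sub:M}, it suffices to construct a lift with the required normalization on some open neighbourhood of $M_0$. We may assume that $S$ and $U$ are affine, so that $\Mc_d=[Y/H]$ with $Y=\Spec B$ and $H=\GL_d$. The torsor $E_Y=Y\times_{\Zc}E$ is a smooth separated algebraic space over $Y$, and $H$ acts on it through the first factor.

\emph{Step 1: a section up to homeomorphism.} Let $\mathcal F\to Y$ be the projective scheme of complete flags of subsheaves of the universal sheaf. It surjects onto $Y$. The graded pieces of the flag define points $x_1,\dots,x_d\in U(\mathcal F)$, and the class of the universal sheaf in $\Zc(\mathcal F)$ is $\sum\AJ(x_i)$. So $\sum s_1(x_i)$ defines an equivariant $Y$-morphism $\mathcal F\to E_Y$. Let $\Sigma$ be its scheme-theoretic image, with ideal $\mathcal I$.

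Over a geometric point of $Y$, the $x_i$ do not depend on the flag, up to order. Thus $\Sigma\to Y$ is proper and bijective on geometric points, hence a finite universal homeomorphism. Let $e_0$ be the point of $\Sigma$ over $M_0$. Choose $\nu\geq2$ such that the $\nu$-th power of the nilradical of $B$ is zero. The subspace defined by $\mathcal I^\nu$ is $\Spec B'$, for a finite equivariant $B$-algebra $B'$. Its fibre $\Sigma_0$ over $M_0$ contains the first infinitesimal neighbourhood of $e_0$ in the fibre $E_{M_0}$.

\emph{Step 2: invariant coordinates.} We claim that the image of $B'^H$ spans $\Oo(\Sigma_0)$ over $k$. Invariants commute with flat base change. So for this step we may assume $S=\Spec\Lambda$, where $(\Lambda,\mf)$ is Noetherian local with residue field $k$. The orbit of the semisimple module $M_0=\bigoplus k(x_i)^{d_i}$ is closed in the closed fibre of $Y$. Let $\af\subset B$ be its ideal. The stabilizer of $M_0$ acts trivially on $E_{M_0}$, so $(B'/\af B')^H=\Oo(\Sigma_0)$.

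Put $A=\Lambda/\mf^{m+1}$ and $\mathcal X_m=[\Spec(B/\af^{m+1})/H]$. On $\mathcal X_m$ the universal sheaf is a direct sum of sheaves supported at the distinct points $x_i$. The coordinates at $x_i$ act on the $i$-th summand by matrices with entries in $\af$. So $\mathcal X_m\to\Mc_d$ factors through the direct sum map on $\prod_i\Nc_{d_i,m}$. By Lemma \ref{lem:formal} and additivity, our torsor is trivial on $\mathcal X_m$.

A trivialization gives an invariant map $\Spec(B'/\af^{m+1}B')\to G_A$. Its image is a single closed point, and it embeds $\Sigma_0$ in $G_k$. Pulling back functions near that point shows that $(B'/\af^{m+1}B')^H\to\Oo(\Sigma_0)$ is surjective. The claim now follows from Lemma \ref{lem:lift}.

\emph{Step 3: cutting out the section.} By Step 2 there are $y_1,\dots,y_c\in B'^H$ whose differentials form a basis of the cotangent space of $E_{M_0}$ at $e_0$. Diagonal matrices with their standard flag give an $\Sf_d$-equivariant map $\tilde\epsilon\colon U^d\to\Sigma$. So $\tilde\epsilon^*y_i$ is a function on $\Sym^dU$. Subtracting its pullback under $\sigma$, we arrange that $\tilde\epsilon^*y_i=0$. Then $y_i$ is invariant and vanishes at all points of $\Sigma$ over split points. Every orbit closure contains such a point, so $y_i$ is nilpotent.

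Let $Y'=\Spec B'/(y_1,\dots,y_c)$. The map $Y'\to Y$ is an equivariant finite universal homeomorphism. We show that it is \'etale at $e_0$. On an \'etale neighbourhood of $e_0$ in $E_Y$, lifts of the $y_i$ cut out a subscheme $Y''$ which is \'etale over $Y$. It contains $\Sigma$ set-theoretically. Since $\Sigma\to Y$ is a universal homeomorphism, the two sets agree near $e_0$. So $\mathcal I$ restricts to a nilpotent ideal on $Y''$, and $\mathcal I^\nu$ restricts to zero. This means that $Y''=Y'$ near $e_0$.

Hence $Y'\to Y$ is an isomorphism over an $H$-stable open neighbourhood of $M_0$. Its inverse is the required lift. It is normalized because $\tilde\epsilon$ factors through $Y'$.
\end{proof}

\subsection{The Albanese property of zero-cycles}

\begin{theorem}\label{thm:albZ}
Let $G$ be a commutative $S$-group scheme.
\begin{enumerate}
\item The map $\AJ^*\colon\Hom(\Zc,G)\to G(U)$ is bijective.
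\item If $G$ is smooth and separated, $\AJ^*\colon\Ext^1(\Zc,G)\to H^1(U,G)$ is injective.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) For $g\in G(U)$, the map $\sum g(x_i)\colon U^d\to G$ descends to $\Sym^dU$. Its composite with $\sigma$ is additive in exact sequences. By Lemma \ref{lem:pres} it defines a homomorphism $\Zc\to G$ extending $g$.

Conversely, let $\phi\colon\Zc\to G$ vanish on $U$. Its restriction to each $\Mc_d$ is null. For $M\in\Mc_d(T)$, Proposition \ref{prop:null} gives $r\phi(M)=\phi(M^r)=0$ for all large $r$. Taking two consecutive values of $r$, we get $\phi(M)=0$.

(2) Let $E$ be an extension which is trivial as a torsor over $U$, and choose $s_1\colon U\to E$ lifting $\AJ$. Let $M\in\Mc_d(T)$. Two normalized lifts differ by a null morphism on their common domain. So for large $r$, Propositions \ref{prop:null} and \ref{prop:local} show that the values of the normalized lifts at $M^r$ glue to an element $t(M^r)\in E(T)$.

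For normalized lifts $t,t_1,t_2$, the morphism $(N_1,N_2)\mapsto t(N_1\oplus N_2)-t_1(N_1)-t_2(N_2)$ is null. Proposition \ref{prop:null} therefore also gives, for any $M,M'$,
\begin{equation}\label{eq:add}
t(M^r\oplus M'^{r'})=t(M^r)+t(M'^{r'})\qquad(r,r'\gg0).
\end{equation}
Taking $M'=M$ shows that
\[
s(M)=t(M^{r+1})-t(M^r)
\]
does not depend on $r\gg0$. It lifts the class of $M$ and commutes with base change. By \eqref{eq:add} it is additive for direct sums.

Let $0\to M'\to M\to M''\to0$ be exact and let $M_\lambda$ be as in \eqref{eq:rees}. The sheaves $M_\lambda$ and $M$ have the same class in $\Zc(\Ab^1_T)$. So $s(M_\lambda)-s(M)$ is a map $\Ab^1_T\to G$. It vanishes on the schematically dense open set where $\lambda$ is invertible, hence everywhere. At $\lambda=0$ we find $s(M)=s(M')+s(M'')$. By Lemma \ref{lem:pres}, $s$ defines a homomorphism $\Zc\to E$ which splits the extension.
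\end{proof}

\section{Reciprocity}

It remains to pass from zero-cycles to their classes. By \eqref{eq:les} this is a question about $C_1$.

\subsection{Rational equivalences have no characters}

\begin{proposition}\label{prop:C1}
Let $X/S$ be smooth and projective and let $D=\emptyset$. Then $\Hom(C_1,G)=0$ for every commutative group scheme $G$ which is locally of finite type.
\end{proposition}

\begin{proof}
Let $\phi\colon C_1\to G$. It suffices to show $\phi(c)=0$ for $c\in C_1(A)$, where $\Spec A$ is an Artin point with residue field $k$. We may also assume that $c$ is a section of the presheaf of Example \ref{ex:C1}.

Every map $\Pb^1_A\to G$ is constant. On the closed fibre this follows from Chevalley's structure theorem, and the map then lands in an affine open subset. So it is enough to join $c$ to $0$ by families over $\Pb^1_A$.

Removing finitely many points from the support and using additivity, we may assume that $c$ comes from $K_1(W\on Y)$. Here $W\subset X_A$ is an affine open subset, and $Y\subset W$ is a closed irreducible curve, smooth over $A$ and cut out by $n-1$ equations. We are free to shrink $W$ around the generic point of $Y$. By formal smoothness, the completion of $W$ along $Y$ is isomorphic to the completion of $Y\times\Ab^{n-1}$ along $Y\times0$.

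Let $T$ be $\Spec A$ or $\Pb^1_A$, and let $V\subset Y_T$ be open and dense in every fibre. Write $\mathsf N(V)$ for the category of perfect complexes on $V\times\Ab^{n-1}$ supported on $V\times0$. Perfect complexes with support depend only on the completion along the support \cite[2.6.3]{TT}. So we have maps $K_1(\mathsf N(V))\to C_1(T)$, compatible with restriction to the $A$-points of $\Pb^1_A$.

Choose a unit $g$ on $Y$ which is non-constant on $Y_k$. Let $(a:b)$ be the coordinates on $\Pb^1_A$, and put
\[
V=\{ag+b\neq0\},\qquad h=\frac{ag}{ag+b}\in\Oo(V).
\]
The set $V$ is dense in every fibre. The objects of $\mathsf N(V)$ are the complexes supported on $V\times0$ which are perfect over $V$. So pushforward along $(v,t)\mapsto(v,h(v)t)$ is an exact endofunctor of $\mathsf N(V)$, compatible with base change. Applying it to the pullback of $c$ gives an element of $C_1(\Pb^1_A)$. At $(1:0)$ we have $h=1$ and recover $c$. At $(0:1)$ we have $h=0$ and obtain the pushforward of a class in $K_1(Y)$ along the zero section.

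After shrinking $Y$, this class is a unit $u$. Choose $g$ anew so that both $g$ and $gu$ are non-constant on $Y_k$. Then $(agu+b)/(ag+b)$ is a unit on a fibrewise dense open subset of $Y\times\Pb^1$. It equals $u$ at $(1:0)$ and $1$ at $(0:1)$. Hence $\phi(c)=0$.
\end{proof}

\subsection{Determinants}

Let $\Pic^{\Zb}(T)$ be the spectrum attached to the Picard groupoid of graded line bundles on $T$. It receives the determinant map from $\tau_{\geq0}\Kb(T)$, and its homotopy sheaves are $\pi_0=\Zb$ and $\pi_1=\Gm$. Write $f$ for the projection to $T$. A line bundle $L$ on $U$ defines a map of presheaves of spectra
\begin{equation}\label{eq:delta}
\delta_L=\det\circ\, Rf_*\circ\bigl([L]-1\bigr)\colon K^{(0)}\longrightarrow\Pic^\Zb .
\end{equation}

\begin{lemma}\label{lem:det}
The sheaf $E_L=\pi_0\fib(\delta_L)$ is an extension of $\Zc_U$ by $\Gm$, with $\AJ^*E_L\cong L$. If $U=X\setminus D$ and $\delta_L$ extends to the presheaf $T\mapsto\tau_{\geq0}\Kb(X_T,D_T)$, then $E_L$ comes from $\Ext^1(\Jc_{X,D},\Gm)$.
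\end{lemma}

\begin{proof}
If $T$ is local, a closed subset of $U_T$ which is finite over $T$ is semilocal, and $L$ is trivial in a neighbourhood of it. So $\delta_L$ induces zero on homotopy sheaves, and the long exact sequence gives the extension. Its fibre over $\AJ(x)$ is the torsor of trivializations of $\delta_L(\Oo_x)=x^*L$.

Now suppose that $\delta_L$ extends. Put $P^{(i)}=\fib(K^{(i)}\to\Pic^\Zb)$ for $i\geq0$. Then $P^{(i)}/P^{(i-1)}=K^{(i)}/K^{(i-1)}$ for $i\geq1$. So the boundary maps of this filtration form a complex
\[
C_2\longrightarrow C_1\longrightarrow\pi_0P^{(0)}=E_L
\]
lying over $C_2\to C_1\to C_0$. Hence $E_L$ splits over $C_1/\partial C_2$, and we conclude by \eqref{eq:les}.
\end{proof}

\subsection{Proof of the main theorems}\label{sub:proof}

\begin{proof}[Proof of Theorems \ref{thm:J} and \ref{thm:Z}]
Let $(V,\Ac)$ be either $(U,\Zc_U)$ or $(X,\Jc_X)$. By \eqref{eq:les} and Proposition \ref{prop:C1}, we have $\Hom(\Jc_X,G)=\Hom(\Zc_X,G)$ and $\Ext^1(\Jc_X,G)\subset\Ext^1(\Zc_X,G)$. So Theorem \ref{thm:albZ} gives (1) in both cases, as well as the injectivity in (2) for smooth separated $G$.

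Surjectivity for $G=\Gm$ follows from Lemma \ref{lem:det}, since for projective $X$ the formula \eqref{eq:delta} makes sense on all perfect complexes. Applying the case $G=\Gm$ to $V_T/T$ for every $T$ proves (3).

Let $G_0=\Res_{S'/S}\Gm$ with $S'/S$ finite flat. A line bundle on a finite $T$-scheme is trivial locally on $T$. So the map in (2) for $G_0$ is the map for $\Gm$ over $S'$, and it is bijective. For an exact sequence $0\to G\to G_0\to G_1\to0$ with $G_1$ a smooth separated group scheme, compare
\begin{equation}\label{eq:five}
\Hom(\Ac,G_0)\to\Hom(\Ac,G_1)\to\Ext^1(\Ac,G)\to\Ext^1(\Ac,G_0)\to\Ext^1(\Ac,G_1)
\end{equation}
with the cohomology sequence of $V$. The first, second and fourth comparison maps are bijective and the fifth is injective. By the five lemma, the map in (2) is bijective for $G$.

Such a sequence exists for finite locally free $G$, with $S'$ the Cartier dual of $G$. It also exists for an affine algebraic group $G$ over a field. There we take $S'$ to be the spectrum of the image of the commutative algebra $\Oo(G)^\vee$ in the endomorphisms of a faithful representation.

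Finally, let $G$ be any commutative algebraic group over a field. It is an extension of an abelian variety $A$ by an affine group $N$ \cite[\S2]{Br}. Embed $N$ in a smooth affine commutative group $N_0$. Then $G$ embeds in the smooth group $G_0=(G\times N_0)/N$. In \eqref{eq:five} with $G_1=G_0/G$, the first two comparison maps are bijective and the fourth is injective. So the third is injective.

For surjectivity, let $\alpha\in H^1(V,G)$. As $V$ is regular, $H^1(V,A)$ is a torsion group \cite[XIII, 2.6]{Ra}. Let $l>0$ kill the image of $\alpha$. Then $\alpha$ comes from $H^1(V,G')$, where $G'\subset G$ is the preimage of $A[l]$. The group $G'$ is affine, so $\alpha$ comes from an extension of $\Ac$.
\end{proof}

\subsection{Conductors}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
For $Y=X$ or $Y=mD$, let $\mathsf D(Y)$ be the category of bounded coherent complexes on $Y$ of finite Tor-dimension over $S$. Since $Y$ is flat and projective over $S$, there are biexact pairings
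\[
\mathsf D(Y)\times\Perf(Y_T)\to\Perf(T),\qquad (Q,P)\mapsto Rf_*(Q_T\otimes^{\mathbf L}P),
\]
natural in $T$ \cite[III, 4.8]{SGA6}. By the projection formula, pushforward in the first variable is adjoint to restriction in the second. Write $\Kb_m(T)=\Kb(X_T,mD_T)$. We obtain maps to the mapping spectra of presheaves
\[
\cofib\bigl(\Kb(\mathsf D(mD))\to\Kb(\mathsf D(X))\bigr)\longrightarrow\Map(\Kb_m,\Kb),
\]
compatible as $m$ grows.

By flatness, $\Perf(X)\subset\mathsf D(X)$. By the Artin--Rees lemma, the objects of $\mathsf D(X)$ supported on $D$ form the category $\varinjlim\mathsf D(mD)$. The localization sequence therefore gives
\[
\Kb(U)=\cofib\bigl(\Kb(X\on D)\to\Kb(X)\bigr)\longrightarrow\varinjlim_m\Map(\Kb_m,\Kb).
\]
After restriction along $K^{(0)}\to\Kb_m$, this is the map induced by the same pairing on $U$, because complexes supported on $D$ pair to zero with complexes supported in $U_T$.

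For a line bundle $L$ on $U$, the class $[L]-1\in K_0(U)$ thus extends $\delta_L$ to $\tau_{\geq0}\Kb_m$ for some $m$. Lemma \ref{lem:det} gives (2).

A unit $g$ on $U$ defines a class in $K_1(U)$. For some $m$ it yields natural maps $K_0(X_T,mD_T)\to K_1(T)\to\Gm(T)$ which send $[\Oo_x]$ to $g(x)$. The group $\partial C_1$ maps to zero in the sheaf associated with $K_0(X_T,mD_T)$. So the character of $\Zc_U$ attached to $g$ factors through $\Jc_{X,mD}$. Applying this over $S'$ and using Theorem \ref{thm:albZ}(1) proves (1).
\end{proof}

\begin{corollary}\label{cor:isogeny}
Let $F$ be the function field of a smooth variety of positive dimension over a field $k$, and let $G$ be a finite commutative $k$-group scheme. Every $G$-torsor over $F$ is the pullback of an extension of $\Jc_{X,D}$ by $G$, for some projective model $X$ of $F$ and some effective Cartier divisor $D$.
\end{corollary}

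\begin{proof}
Choose $0\to G\to G_0\to G_1\to0$ with $G_0=\Res_{S'/k}\Gm$, as in \S\ref{sub:proof}. Since $H^1(F,G_0)=0$, the torsor is the pullback of $G_0\to G_1$ along a map $g\colon U\to G_1$ from a smooth affine model $U$. Let $X$ be a projective closure of $U$, with hyperplane section $D_0$ at infinity. The group $G_1$ is affine, so by Theorem \ref{thm:cond}(1) the map $g$ factors through $\Jc_{X,mD_0}$ for some $m$. Pull back the isogeny $G_0\to G_1$ to this Jacobian.
\end{proof}

\end{document}
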